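\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\one}{\mathbf{1}}
\def\mn{\medskip\noindent}

\begin{document}

\title{Cutoff and a phase transition for the $L$-reversal chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In Durrett's model of chromosome inversions, $n$ markers lie on a circle, and at rate one a random arc of length at most $L$ is reversed. We prove that for every choice of $L=L(n)\le n-2$ the chain has cutoff in total variation at time
$$
\max\left\{\frac n2,\ \frac{3n^3}{\pi^2(L+1)(L+2)(L+3)}\right\}\log n .
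$$
There is therefore a phase transition at $L\sim(6/\pi^2)^{1/3}n^{2/3}$. Below it, the last trace of the ancestral order is the rough location of the markers. Above it, the last trace is a few unbroken adjacencies. The proof combines a collision expansion for sparse sets of markers in a typical environment with an entropy estimate for the whole chromosome.
\end{abstract}

\noindent\textbf{Keywords}\ random reversals, genome rearrangement, mixing time, cutoff, phase transition

\section{General motivation}

Related species often carry the same genes in different orders, largely because of inversions. The parsimony method estimates the number of inversions by the length of a shortest scenario joining the two orders. Berestycki and Durrett (2006) located the point at which this estimate starts to fail. For random transpositions of $n$ markers, and for the breakpoint graph approximation to the reversal distance, the distance grows at speed one up to time $n/2$ and more slowly afterwards.

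After time $n/2$ the estimate is biased, but the gene order is still informative. The underlying question is when it stops carrying any information about the ancestor, so that no method can work. This is a question about mixing times. Durrett (2003) raised it for uniformly chosen reversals, and for the $L$-reversal chain, in which only arcs of length at most $L$ are reversed.

There are two visible obstacles to mixing. Each reversal breaks two adjacencies, so some ancestral adjacencies survive until time $(n/2)\log n$. Also, each marker performs a random walk, which needs time of order $n^3/L^3$ to travel around the circle. Durrett conjectured that the mixing time has order $\max(n,n^3/L^3)\log n$. He proved the lower bound, using the method of Wilson (2004), and an upper bound of order $(n^3/L^2)\log n$. Cancrini, Caputo and Martinelli (2006) showed that the relaxation time has order $\max(n,n^3/L^3)$. Morris (2009) obtained an upper bound within a factor $\log^2n$ of the conjecture. For $L=1$ the chain is the adjacent transposition shuffle, for which cutoff is due to Lacoin (2016) on the segment and to Defant (2026) on the cycle.

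We determine the mixing time to first order for all $L$. The two obstacles turn out to be the only ones, and the slower of them gives the exact constant. The order conjectured by Durrett is a consequence.

The most delicate range is $n^{2/3-o(1)}\le L\ll n$, where the adjacencies matter. The sharp constant $n/2$ for random transpositions was found by Diaconis and Shahshahani (1981) through an $L^2$ bound. Here the $L^2$ mixing time has the wrong order. As Morris points out, the two halves of the chromosome remain separated up to time $t$ with probability $e^{-O(tL/n)}$, which makes the $L^2$ mixing time at least of order $n^2/L$. Cancrini, Caputo and Martinelli found the same obstruction to the log-Sobolev method. We will discard such atypical histories in a way that preserves the cancellations on which an $L^2$ bound depends.

\section{The reversal chain and the gate process}

Let $1\le L\le n-2$. The sites are the points of $\Z_n$, and $|z|$ is the cyclic distance from $z$ to $0$. Each arc $[v,v+l]$, with $v\in\Z_n$ and $1\le l\le L$, is reversed at rate $1/(nL)$. This move \emph{cuts} the edges $\{v-1,v\}$ and $\{v+l,v+l+1\}$, so every edge is cut at rate $2/n$. Let $g_t(x)$ be the position at time $t$ of the marker that started at $x$. Let $d(t)$ be the total variation distance between the law of $g_t$ and the uniform law on $S_n$. Put
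$$
T=\max\left\{n,\ \frac{6n^3}{\pi^2(L+1)(L+2)(L+3)}\right\},\qquad T_1=\frac{n^3}{L^3}.
$$
Throughout, $n$ is large, and the constants $C,c>0$ and all $o(1)$ terms are uniform in $L$. In particular $T_1\le CT$. For matrices, $\|\cdot\|$ is the $\ell^2$ operator norm and $\|\cdot\|_{\HS}$ is the Hilbert--Schmidt norm. We often use Schur's test: if a matrix has nonnegative entries, its squared norm is at most its largest row sum times its largest column sum.

One marker performs a symmetric random walk, whose transition matrix we call $p_t$. Its eigenfunctions are $e_m(x)=e^{2\pi imx/n}$, with eigenvalues $e^{-\gamma_mt}$, where
$$
\gamma_m=\frac2{nL}\sum_{j=1}^L\left(\left\lfloor\frac{L-j}2\right\rfloor+1\right)\left(1-\cos\frac{2\pi mj}n\right).
$$
The terms with $j\le\lceil L/2\rceil$ give $\gamma_m\ge c(L/n)\min\{1,(mL/n)^2\}$ for $1\le m\le n/2$. If $L=o(n)$ and $m$ is fixed, Taylor's formula gives $\gamma_m\sim m^2\pi^2(L+1)(L+2)(L+3)/(6n^3)$. Hence
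\begin{equation}\label{gap}
\min_{m\ne0}\gamma_m\ge\frac{1-o(1)}T,\qquad\text{and}\qquad \gamma_1\sim\frac1T\ \text{ if }T>n .
\end{equation}

The proof uses the parameters
$$
u=(\log n)^{1/10},\qquad W=uT,\qquad D=\lceil e^{u^2}\rceil,\qquad \rho=e^{-u^3}.
$$
In the list $\log n$, $e^u$, $D$, $1/\rho$, $n$, each term exceeds every fixed power of the one before. Time will be divided into windows of length $W$.

We now split the randomness into an environment and a collection of coins. Let
$$
w=\lceil Dn/T\rceil\le D,\qquad \beta=Dn/(wT)\le1 .
$$
If $w>1$ then $T<Dn$, so $L\ge n^{0.6}$ is much larger than $w$. Give each arc $[v,v+l]$ with $2w-1\le l\le L$ a Poisson clock of rate $\beta/(nL)$, and call a ring of this clock a \emph{gate}. At a gate we toss a fair coin and reverse either $[v,v+l]$ or $[v+w,v+l-w]$. An arc with fewer than two sites is left alone. The two outcomes differ only on the \emph{ends} of the gate, which are its first $w$ sites and its last $w$ sites. The first outcome exchanges the two ends and the second fixes them. Gates reverse a given arc at rate at most $1/(nL)$, and we add ordinary clocks to bring the total up to $1/(nL)$. This constructs the chain.

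The \emph{environment} $\omega$ consists of the times and locations of all rings, together with a spare set of coins. Using the spare coins in place of the true ones gives a copy $g^0_t$ of the chain that is determined by $\omega$.

A marker \emph{meets} a gate if it lies in one of the ends at that moment. This happens at the constant rate
$$
\lambda=\frac{2w\beta(L-2w+2)}{nL}\in\left[\frac DT,\frac{2D}T\right].
$$
Two markers \emph{share} a gate if both meet it. Given $\omega$, the trajectory of a marker is specified by its starting point and by the coins at the gates it meets. Hence the probabilities of trajectories that share no gate multiply.

\section{Limit theorems}

Here we state the results and outline the arguments. The full proofs are in Sections 4 to 7.

\subsection{The cutoff time}

\begin{theorem}\label{main}
For every sequence $1\le L(n)\le n-2$ and every $0<\delta<1$, as $n\to\infty$,
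$$
d\left((1-\delta)\frac T2\log n\right)\to1,\qquad d\left((1+\delta)\frac T2\log n\right)\to0 .
$$
\end{theorem}

\mn{\bf Remark.} If $L\sim an^{2/3}$, the mixing time is asymptotic to $\max\{1/2,\,3/(\pi^2a^3)\}\,n\log n$. The transition is at $a=(6/\pi^2)^{1/3}\approx0.847$. Allowing longer inversions beyond this point does not speed up mixing to first order. We do not determine the width of the cutoff window, and we do not treat signed markers.

\mn{\bf Sketch of the proof.} The lower bound uses the two obstacles of Section 1. For the upper bound we remove an event of small probability and apply Plancherel's formula. Representations that can be seen by following at most $\rho n$ markers are controlled by Theorem \ref{sparse}. Apart from their twists by the sign, which decay quickly, all others have dimension at least $2^{\rho n}$. Theorem \ref{dense} shows that the truncated law is too spread out to have much weight on them. This last use of large dimension is standard, see Gowers (2008). \qed

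\subsection{The sparse regime}

Let $\Omega_k$ be the set of $k$-tuples of distinct sites. Let $\Top_k$ be the space of functions on $\Z_n^k$ that vanish off $\Omega_k$ and sum to zero in each coordinate when the others are held fixed. Equivalently, $\Top_k$ is the orthogonal complement in $\ell^2(\Omega_k)$ of the functions of $k-1$ coordinates. It is invariant under permutations of the sites.

\begin{theorem}\label{sparse}
There is an event $\Gc$, determined by the environment on $[0,W]$ and with $P(\Gc^c)\le CD^{-1/4}$, such that the matrices
$$
K_k(x,y)=P(g_W(x)=y,\ \Gc),\qquad x,y\in\Omega_k,
$$
satisfy, uniformly in $1\le k\le\rho n$ and with $q=\lceil u^8\rceil$,
\begin{align}
\big\|K_k|_{\Top_k}\big\|&\le e^{-(1-o(1))uk},\label{op}\\
\|K_k^q\|_{\HS}^2&\le k!\,n^{o(1)k}.\label{hs}
\end{align}
\end{theorem}

\mn{\bf Sketch of the proof.} Given $\omega$, markers move independently until they share a gate, and we expand around independent motion. An independent marker contributes a factor of about $e^{-W/T}=e^{-u}$. In a typical environment no sparse set stays crowded, so chance meetings are rare. The only cheap way to share gates is then to travel in close pairs. A close pair avoids being cut with probability at most about $e^{-2W/n}$, which is again at most $e^{-u}$ per marker. \qed

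\mn{\bf Remark.} Representing a shuffle through fair coins that exchange cards is the starting point of Morris (2009). Our coins exchange whole blocks, which lets a marker gain much more than one bit of randomness per cut. The expansion is of Mayer type, and is similar in spirit to the information percolation of Lubetzky and Sly (2016).

\subsection{The dense regime}

Write $\KL(\cdot\,\|\,\cdot)$ for relative entropy.

\begin{theorem}\label{dense}
If $t\ge3u^8T$, the relative entropy of the law of $g_t$ with respect to the uniform law is at most $\rho^3n$.
\end{theorem}

\mn{\bf Sketch of the proof.} Divide the circle into blocks. Reversals with a fixed left endpoint put a uniformly chosen marker at that endpoint, so the entropy of the order inside the blocks is bounded by the entropy production. The assignment of markers to blocks at a later time is a random hash of their present positions, and it retains at most half of the present entropy, up to a small error. As in Morris (2009), both estimates use the chain rule. The second is a relative of the leftover hash lemma of Impagliazzo, Levin and Luby (1989). \qed

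\medskip Note that $u^8T=o(T\log n)$, so this stage does not affect the constant.

\section{A typical environment}

\subsection{Preliminary results: the distance between two markers}

The difference between the positions of two markers is a Markov chain. We need two versions of it. In the \emph{common} chain, on $\Z_n\setminus\{0\}$, both markers follow $g_t$. In the \emph{private} chain, on $\Z_n$, they use the same environment but independent coins. Both chains have symmetric rates and commute with $z\mapsto-z$. For either one, write $\Ac$ for the generator, $P_t$ for the semigroup, and $\Ec(f)=-\langle f,\Ac f\rangle$. Inner products are taken with respect to counting measure.

\begin{lemma}\label{sob}
For either chain and every even function $f$ there is a number $f_*$ with the following properties.

(a) $\sum_{z\ne0}(f(z)-f_*)^2\le CT\,\Ec(f)$.

(b) Suppose that $\nu$ is supported on $0<|z|\le s$, where $L\le s\le n$, and that $|\nu|\le C/L$ and $\sum|\nu|\le C$. Then
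$$
n\Big(\sum_z\nu(z)(f(z)-f_*)\Big)^2\le C\left(\frac{n^2\log n}{L^2}+\frac{T_1s}n\right)\Ec(f).
$$
\end{lemma}

\begin{proof}
Let $\ell=\lceil L/20\rceil$ and $M=\lceil n/(2\ell)\rceil$. Put $\Lambda_i=\{(i-1)\ell+1,\dots,i\ell\}$, let $f_i$ be the mean of $f$ on $\Lambda_i$, and set $f_*=f_2$.

Take $z\in\Lambda_i$ and $z+j\in\Lambda_{i+1}$ with $i\le M$, and suppose the markers are at $x$ and $x+z$. For $0\le a<\min(z,\ell)$, the arc $[x-j-a,x+a]$ has length $j+2a\le4\ell-3\le L$ and does not contain $x+z$. Reversing it changes the difference to $z+j$. In either chain this reversal is applied to both markers at rate at least $1/(2nL)$. With $r(z)=f(z)-f_{i+1}$ for $z\in\Lambda_i$, Jensen's inequality gives
$$
\sum_{z=1}^{M\ell}\min(z,\ell)\,r(z)^2\le Cn\,\Ec(f),\qquad\text{and so}\qquad\sum_{i=2}^M(f_i-f_{i+1})^2\le\frac{Cn}{\ell^2}\Ec(f).
$$
It follows that $(f_{i+1}-f_*)^2\le Ci\,n\ell^{-2}\Ec(f)$. Now write $f(z)-f_*=r(z)+(f_{i+1}-f_*)$. Summing the squares gives (a). For (b), apply Cauchy--Schwarz to the first term, using $\sum_z\nu(z)^2/\min(|z|,\ell)\le CL^{-2}\log n$, and use $i\le Cs/L$ in the second.
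\end{proof}

Since $T\ge cn^{1/3}T_1^{2/3}$, we have $n^2L^{-2}\log n\le Tn^{-1/4}$. Thus for two probability vectors $\nu,\nu'$ as in (b),
\begin{equation}\label{theta}
n\langle\nu-\nu',f\rangle^2\le\Theta_s\,\Ec(f),\qquad\text{where }\ \Theta_s=C\left(Tn^{-1/4}+T_1s/n\right).
\end{equation}
We also use a consequence of the spectral theorem. Suppose that $\xi$ is even and $\langle\xi,f\rangle^2\le A\,\Ec(f)$ for all even $f$. Then the spectral measure $m_\xi$ of $\xi$ for $-\Ac$ satisfies $\int\mu^{-1}m_\xi(d\mu)\le A$, and hence
\begin{equation}\label{hminus}
\int_0^\infty\langle\xi,P_t\xi\rangle\,dt\le A,\qquad\|P_t\xi\|^2\le A/t .
\end{equation}

\subsection{One marker given the environment}

Let $G_{(t)}(x,y)=P(g_t(x)=y\mid\omega)$. This matrix is doubly stochastic and has mean $p_t$. It is a product of symmetric matrices, one for each ring, so by time reversal it has the same law as its transpose.

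\begin{lemma}\label{quenched}
For $t\ge T$ we have $E\|G_{(t)}\|_{\HS}^2\le C$. For $t=W/2$ we have $E\|G_{(t)}-p_t\|_{\HS}^2\le CD^{-1/2}$.
\end{lemma}

\begin{proof}
Use the private chain, and let $h_t=P_t\delta_0$. Then $y(t):=E\|G_{(t)}\|_{\HS}^2=nh_t(0)$. By the spectral theorem, $y$ is decreasing, $-y'(t)\le2y(t/2)/t$, and $\Ec(h_t)\le y(t)/(nt)$.

The private chain leaves $0$ at rate $\lambda/2$. Its jump distribution $\nu_*$ is even, is supported on $0<|z|\le L$, and is bounded by $C/L$. Thus $y'=(\lambda/2)\,n(\langle\nu_*,h_t\rangle-h_t(0))$. Let $\nu$ be an even probability vector whose conditional law on $z\neq0$ satisfies the hypotheses of Lemma \ref{sob}(b). Comparing that conditional law with $\nu_*$ by (\ref{theta}) gives
\begin{equation}\label{flat}
n\,|h_t(0)-\langle\nu,h_t\rangle|\le-\frac{2y'(t)}\lambda+\left(\frac{\Theta_s\,y(t)}t\right)^{1/2}.
\end{equation}
Take $\nu$ uniform and $s=n$. For $t\ge T/2$ we get $y-1\le-2y'/\lambda+C\sqrt y$. So $y'\le-\lambda y/4$ whenever $y$ exceeds a suitable constant. Since $y\le n$ and $\lambda T\ge D\gg\log n$, the first assertion follows.

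Now let $t=W/2$ and $G=G_{(t)}$. If $L>n^{0.9}$, let $\nu$ be uniform and $s=n$. Otherwise let $s=n/D$, and let $\nu$ be the law of the difference of two independent uniform points in an interval of $\lfloor s\rfloor$ sites. In both cases $\Theta_s\le CT/D$, and the Fourier coefficients $\hat\nu(m)$ lie in $[0,1]$. Let $S$ be convolution by $\nu$. Since $(1-S)^2\le1-S$, (\ref{flat}) gives
$$
E\|G(1-S)\|_{\HS}^2\le n\big(h_t(0)-\langle\nu,h_t\rangle\big)\le CD^{-1/2}.
$$
As $EG=p_t$, the same bound holds for $(G-p_t)(1-S)$, and by transposition for $(1-S)(G-p_t)$.

It remains to bound $S(G-p_t)S$. This vanishes when $\nu$ is uniform, so assume $L\le n^{0.9}$. For $m\ne0$ and any $m'$, consider the martingale
$$
n^{-1}e^{-\gamma_m(t-t')}\langle e_{m'},G_{(t')}e_m\rangle,\qquad0\le t'\le t .
$$
A ring multiplies $G_{(t')}$ on the right by a matrix $R$, which is a reversal or the average of two. The vector $(R-1)e_m$ is supported on at most $L+1$ sites, and $|G_{(t')}^{\mathsf T}e_{m'}|\le1$ pointwise. So the squared jump is at most $e^{-2\gamma_m(t-t')}(L+1)n^{-2}\|(R-1)e_m\|^2$. By convexity, the sum of $\|(R-1)e_m\|^2$ against the rates is at most $2\gamma_mn$. The variance of the martingale is therefore at most $(L+1)/n$. Finally $\sum_m\hat\nu(m)^2=n\sum_z\nu(z)^2\le2D$, so
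$$
E\|S(G-p_t)S\|_{\HS}^2\le4D^2(L+1)/n\le D^{-1/2}.\qedhere
$$
\end{proof}

\subsection{The good event}

Let $G_1$ and $G_2$ be the one-marker matrices, given $\omega$, for the two halves of $[0,W]$. Put $G=G_1G_2$ and $p=p_{W/2}$. For $A\subset\Z_n$, let $\Gamma(A)$ be the number of ordered pairs of distinct points of $A$ within distance $2L$ of each other. Define $\Gc$ to be the event that the following three conditions hold.

\mn(G1) $\|G_i-p\|_{\HS}\le D^{-1/8}$ for $i=1,2$.

\mn(G2) Whatever the coins, no marker meets more than $D^2$ gates during $[0,W]$.

\mn(G3) For every set $A$ with $|A|\le2D^2\rho n$, we have $\int_0^W\Gamma(g^0_tA)\,dt\le5\rho^{1/8}LW|A|$.

\begin{lemma}\label{good}
$P(\Gc^c)\le CD^{-1/4}$.
\end{lemma}

\begin{proof}
For (G1), use Lemma \ref{quenched} and Markov's inequality.

If some trajectory from $x$ meets $D^2$ gates, then given $\omega$ the true coins follow it through these gates with probability $2^{-D^2}$. The true number of gates met is Poisson with mean $\lambda W\le2Du$. So (G2) fails with probability at most $n(4eu/D)^{D^2}$.

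If $2L\ge\sqrt\rho\,n$, then (G3) follows from $\Gamma(A)\le|A|^2$. Otherwise let $\nu_1$ and $\nu_2$ be uniform on $0<|z|\le2L$ and on $0<|z|\le\sqrt\rho\,n$, and let $\xi=\nu_1-\nu_2$. Define a matrix with zero diagonal by
$$
\Xi(a,b)=\frac1W\int_0^W\xi\big(g^0_t(b)-g^0_t(a)\big)\,dt .
$$
We bound its second moment as in Kipnis and Varadhan (1986). Counting measure on pairs is stationary, so (\ref{theta}) and (\ref{hminus}), applied to the common chain, give
$$
E\|\Xi\|_{\HS}^2\le\frac{2n}W\int_0^\infty\langle\xi,P_t\xi\rangle\,dt\le\frac{2\Theta_{\sqrt\rho\,n}}W\le C\sqrt\rho .
$$
Hence $\|\Xi\|\le\rho^{1/8}$ outside an event of probability $C\rho^{1/4}$. When this holds, the time average of $\Gamma(g_t^0A)/(4L)$ is at most $\rho^{1/8}|A|+|A|^2\max\nu_2$, for all $A$ simultaneously. Since $\max\nu_2\le1/(\sqrt\rho\,n)$, this implies (G3).
\end{proof}

Let $\Pi$ be the matrix with all entries $1/n$. The entries of $p$ are at most $\|p_{W/4}\|_{\HS}^2/n$, which is at most $C/n$ by Lemma \ref{quenched}. By (G1) and (\ref{gap}), on $\Gc$ we have
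\begin{equation}\label{kappa}
\|G\|_{\HS}\le C,\qquad\|G-\Pi\|\le\kappa,
\end{equation}
where $\kappa=e^{-(1-o(1))u}$ is deterministic.

\section{The sparse regime}

\subsection{Bonds and encounters}

Follow $j\le\rho n$ markers during $[0,W]$, and ignore the others. They divide the circle into $j$ gaps.

If $w>1$, a \emph{bond} is a gap of length at most $w$. An \emph{encounter} is a ring, ordinary or a gate, of an arc $[v,v+l]$ such that one marker is within $3w$ of $v$ and a different marker is within $3w$ of $v+l$. If $w=1$, we declare that there are no bonds, and an encounter is a gate with both ends occupied.

Let $b(x)$ be the number of bonds of a configuration $x$, and let $N$ be the number of encounters. A reversal changes only the gaps that contain its two cuts. A gap produced at a cut can be a bond only if the ring is an encounter. Therefore
\begin{equation}\label{endb}
b(g_Wx)\le m+2N,
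\end{equation}
where $m$ is the number of initial bonds that are never cut.

A marker that belongs to no bond can acquire one, or share a gate, only at an encounter. One encounter affects at most six such markers: one in each end of the gate, and four in new bonds. Therefore
\begin{equation}\label{share}
\#\{\text{markers that share a gate}\}\le2b(x)+6N .
\end{equation}

Let $V_t$ be the total rate of the rings that would be encounters at time $t$, and put $\theta=\rho^{-1/10}$.

\begin{lemma}\label{enc}
On $\Gc$ we have $\int_0^WV_t\,dt\le j/\theta$. Moreover, for any given set of $m$ initial bonds,
$$
E\left[\theta^N;\ \text{none of these bonds is cut},\ \int_0^WV_t\,dt\le j/\theta\right]\le e^{j-2mu}.
$$
\end{lemma}

\begin{proof}
Let $X_t$ be the set of occupied sites. If $w>1$ then $V_t\le Cw^2\Gamma(X_t)/(nL)$ and $W/n\le Du$. If $w=1$ then $V_t\le\beta\Gamma(X_t)/(nL)$ and $\beta W/n=Du$.

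Let $A=\bigcup_{t\le W}(g^0_t)^{-1}X_t$. The image of a marker under $(g^0_t)^{-1}$ changes only when it meets a gate, so (G2) gives $|A|\le2D^2j$. Since $X_t\subset g_t^0A$, (G3) gives
$$
\int_0^WV_t\,dt\le CD^5u\rho^{1/8}j\le j/\theta .
$$

For the second assertion, give each ring a weight. The weight is $0$ if the ring cuts one of the given bonds. Otherwise it is $\theta$ for an encounter and $1$ for any other ring. While the given bonds are intact, choose one edge in each. Each of these edges is cut at rate $2/n$, and a ring that cuts two of them is an encounter. So rings of weight $0$ have total rate at least $2m/n-V_t$. It follows that the product of the weights up to time $t$, multiplied by $\exp(2mt/n-\theta\int_0^tV)$, is a supermartingale. Since $W/n\ge u$, the result follows.
\end{proof}

For $x,y\in\Omega_j$, let $Q^\omega_j(x,y)$ be the probability, given $\omega$, that $g_W(x)=y$ and each of the $j$ markers shares a gate with another of them. Put $Q_j=E[Q_j^\omega;\Gc]$.

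\begin{lemma}\label{Q}
$\|Q_j\|\le(Ce^{-u})^j$ for $j\le\rho n$.
\end{lemma}

\begin{proof}
By Lemma \ref{enc}, replacing $\Gc$ with the event $\{\int V\le j/\theta\}$ can only increase the entries. The resulting matrix is symmetric, by time reversal. Consider its block with $b(x)=b_0$ and $b(y)=b_1$. If exactly $m$ initial bonds are never cut, then (\ref{endb}) and (\ref{share}) give
$$
N\ge\max\{(j-2b_0)_+/6,\ (b_1-m)_+/2\}.
$$
Because $\log\theta=u^3/10$, this implies $N\log\theta\ge u(j-2b_0)_++2u(b_1-m)_+$. Sum Lemma \ref{enc} over the at most $2^j$ sets of uncut bonds. The row sums of the block are then at most
$$
(2e)^j\exp\big(-2ub_1-u(j-2b_0)_+\big).
$$
The column sums satisfy the same bound with $b_0$ and $b_1$ exchanged. Since $2b+(j-2b)_+\ge j$ for every $b$, Schur's test bounds the norm of the block by $(2e)^je^{-uj}$. There are at most $(j+1)^2$ blocks.
\end{proof}

The next lemma says that an independent marker rarely meets a prescribed set of gates.

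\begin{lemma}\label{ghost}
Let $\omega\in\Gc$, and let $Z$ be a set of at most $D^2\rho n$ gates. Let $M_Z(x,y)$ be the probability, given $\omega$, that a marker goes from $x$ to $y$ during $[0,W]$ and meets a gate in $Z$. Then $\|M_Z\|\le D^{-1/9}$.
\end{lemma}

\begin{proof}
Define $M_1$ and $M_2$ in the same way for the two halves of the window. Entrywise, $M_Z\le M_1G_2+G_1M_2$. The row and column sums of $M_2$ are at most $1$. The sum of all its entries is at most $2w|Z|$, because each gate is met by exactly $2w$ markers of the full chromosome. So $pM_2$ has row sums at most $Cw|Z|/n$ and column sums at most $1$. By (G1),
$$
\|G_1M_2\|\le\|G_1-p\|+\|pM_2\|\le D^{-1/8}+C(D^3\rho)^{1/2}.
$$
The term $M_1G_2$ is handled in the same way.
\end{proof}

\subsection{Proof of Theorem \ref{sparse}}

We first prove (\ref{op}). Fix $\omega\in\Gc$ and start $k$ markers from $x\in\Omega_k$. Split their joint law according to the set $J$ of markers that share a gate with another marker. For a given $J$, the trajectories in $J$ have their true joint weight, restricted to the event in the definition of $Q^\omega_{|J|}$. The remaining trajectories have independent weights, multiplied by $\chi(J^c)$. Here, for $U\subset J^c$,
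$$
\chi(U)=\one\{\text{no marker of $U$ shares a gate with another marker of $U\cup J$}\}.
$$
By M\"obius inversion,
$$
\chi(J^c)=\sum_{I\subset J^c}\varphi(I),\qquad\text{where }\ \varphi(I)=\sum_{U\subset I}(-1)^{|I\setminus U|}\chi(U).
$$
The quantity $\varphi(I)$ depends only on the trajectories in $I\cup J$. It vanishes if some marker of $I$ shares no gate with another marker of $I\cup J$, because the terms with and without that marker cancel.

Suppose $\varphi(I)\ne0$. Join two markers of $I\cup J$ if they share a gate, and properly two-colour a spanning forest of this graph. Every marker of $I$ has a neighbour of the opposite colour. Taking $I'$ to be the larger colour class within $I$, we obtain
\begin{equation}\label{leaves}
|\varphi(I)|\le2^{|I|}\sum_{\substack{I'\subset I\\|I'|\ge|I|/2}}\ \prod_{a\in I'}\one\{a\text{ shares a gate with a marker of }J\cup(I\setminus I')\}.
\end{equation}

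Let $\psi,\psi'\in\Top_k$ be unit vectors. Consider the term of $\sum_x\psi'(x)E[\psi(g_Wx)\mid\omega]$ indexed by $(J,I)$, and write $j=|J|$, $i=|I|$ and $r=k-i-j$. Let $\psi_J(y_J)$ be the $\ell^2$ norm of $\psi$ over the coordinates outside $J$, and define $\psi'_J$ likewise. We sum over the markers in three steps.

The $r$ markers outside $I\cup J$ are unconstrained, so they contribute the tensor power $G^{\otimes r}$. Since $\psi$ sums to zero in each coordinate, this may be replaced by $(G-\Pi)^{\otimes r}$, which has norm at most $\kappa^r$. We apply this bound for fixed trajectories of $I\cup J$. Only then do we take absolute values and use (\ref{leaves}).

Next fix $I'$ and the trajectories of $J\cup(I\setminus I')$. By (G2), the set $Z$ of gates that they meet has at most $D^2k$ elements. The markers of $I'$ contribute $M_Z^{\otimes|I'|}$, which has norm at most $D^{-i/18}$ by Lemma \ref{ghost}.

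After this step, the trajectories of $I\setminus I'$ enter only through their endpoints. They contribute a tensor power of $G$, which has norm $1$.

The term $(J,I)$ is therefore at most
$$
\kappa^r\,(4D^{-1/18})^i\,\langle\psi'_J,\,Q^\omega_j\psi_J\rangle
$$
in absolute value. The unit vectors $\psi_J$ and $\psi_J'$ do not depend on $\omega$, so we can average over $\omega\in\Gc$ and apply Lemma \ref{Q}. Summing over $J$ and $I$ gives
$$
\big\|K_k|_{\Top_k}\big\|\le\big(\kappa+4D^{-1/18}+Ce^{-u}\big)^k=e^{-(1-o(1))uk}.
$$

We turn to (\ref{hs}). In $x\in\Omega_k$, call a marker a \emph{leader} if the gap just before it is not a bond. Since $kw<n$, there is at least one leader. The leaders by themselves form a configuration without bonds. Write $K_k=\sum_{m=0}^kK^{(m)}$, where $K^{(m)}$ is the contribution of the event that exactly $m$ leaders share a gate with another leader.

Apply (\ref{share}) and Lemma \ref{enc} to the leaders alone. The row sums of $K^{(m)}$ are at most $e^k\theta^{-m/6}$, and its column sums are at most $1$. Hence
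$$
\|K^{(m)}\|^2\le e^k\theta^{-m/6}.
$$

The sum of the squares in a row of $K^{(m)}$ can only increase if we record the final positions of the leaders only. For a given set $R$ of leaders, the resulting matrix is bounded entrywise by
$$
\sum_{J\subset R,\ |J|=m}E\big[Q^\omega_m\otimes G^{\otimes(|R|-m)};\ \Gc\big],
$$
where $Q_m^\omega$ acts on the coordinates in $J$. By (\ref{kappa}), this has Hilbert--Schmidt norm at most $C^kn^{m/2}$. Given $R$ and the positions of the leaders, $x$ is determined by naming the predecessor of each other marker and the length of the bond between them. There are at most $(kD)^k$ choices. Thus
$$
\|K^{(m)}\|_{\HS}^2\le k!\,(CD)^kn^m .
$$

Let $\|\cdot\|_{2q}$ be the Schatten norm, that is, the $\ell^{2q}$ norm of the singular values. Then
$$
\|K^{(m)}\|_{2q}^{2q}\le\|K^{(m)}\|_{\HS}^2\|K^{(m)}\|^{2q-2}\le k!\,(CD)^ke^{kq}\big(n\theta^{-(q-1)/6}\big)^m .
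$$
The last factor is at most $1$, since $q\log\theta\ge u^{11}/10$ while $\log n=u^{10}$. By H\"older's inequality and the triangle inequality,
$$
\|K_k^q\|_{\HS}^2\le\|K_k\|_{2q}^{2q}\le(k+1)^{2q}\,k!\,(CD)^ke^{kq}\le k!\,n^{o(1)k}.
$$
Together with Lemma \ref{good}, this proves Theorem \ref{sparse}. \qed

\section{The dense regime}

Compose $g_t$ with an independent uniform rotation of the sites. Let $f_t$ be the density of the result with respect to the uniform law, and let $H(t)$ be its relative entropy. The relative entropy of $g_t$ itself is at most $H(t)+\log n$.

By rotation invariance, the relative entropy of $f_t$ with respect to its image under the reversal of $[x,x+l]$ does not depend on $x$. Call it $k_t(l)$, with $k_t(0)=k_t(-1)=0$. Reversals are involutions, so the entropy production is
$$
\Ic(t):=-H'(t)=\frac1L\sum_{l=1}^Lk_t(l).
$$

Let $h=\max\{L,\lceil n^{0.6}\rceil\}$, and divide the circle into intervals, called blocks, each having between $h/3$ and $h$ sites. Write $H=H_{\rm out}+H_{\rm in}$. Here $H_{\rm out}$ is the relative entropy of the assignment of markers to blocks, and $H_{\rm in}$ is the conditional relative entropy of the order inside the blocks.

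\subsection{The order inside the blocks}

\begin{lemma}\label{inside}
$H_{\rm in}(t)\le Cu^3T\,\Ic(t)+\rho^4n$.
\end{lemma}

\begin{proof}
Reveal the block assignment, and then the contents of the sites, block by block and from left to right. Let $x$ be a site such that $m$ sites of its block, including $x$, are still hidden. Let $\eta_x$ be the expected relative entropy of the content of $x$, given what has been revealed, with respect to the uniform law on the $m$ candidates. By the chain rule, $H_{\rm in}=\sum_x\eta_x$.

Suppose first that $h=L$. Let $\bar f$ be the average of the images of $f_t$ under the reversals of $[x,x+l]$, for $0\le l<m$. These reversals preserve everything revealed so far. Under $\bar f$, the content of $x$ is conditionally uniform. By data processing and convexity,
$$
\eta_x\le\KL(f_t\|\bar f)\le\frac1m\sum_{l<m}k_t(l)\le\frac{L\,\Ic(t)}m .
$$
Use this when $m>\rho^5L$, and use $\eta_x\le\log n$ otherwise. There are at most $3n/L$ blocks, so $H_{\rm in}\le Cnu^3\Ic+3\rho^5n\log n$, as required.

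Now suppose that $L<h$. Let $a(l)$ be the $L^2$ distance between $\sqrt{f_t}$ and its image under the transposition of $x$ and $x+l$. This transposition is the product of the reversals of $[x,x+l]$ and $[x+1,x+l-1]$. Relative entropy dominates squared Hellinger distance, so $a(l)\le k_t(l)^{1/2}+k_t(l-2)^{1/2}$ for $l\le L$. Hence $L^{-1}\sum_{l\le L}a(l)^2\le4\Ic$.

Writing one transposition as a conjugate of another gives $a(l)\le2a(l')+a(l+l')$. Averaging over $1\le l'\le L/2$, we get $a(l)^2\le C\Ic$ for all $l\le\max\{1,L/2\}$; the case $L=1$ needs no averaging. A transposition at distance at most $h$ is a product of $O(h/L)$ transpositions at such distances. So $a(l)^2\le C(h/L)^2\Ic$ for all $l\le h$.

Repeat the argument of the first case, with transpositions in place of reversals and squared Hellinger distance in place of relative entropy. For a law on at most $n$ points, relative entropy with respect to the uniform law is at most $C\log n$ times squared Hellinger distance. Thus $\eta_x\le C(h/L)^2\,\Ic\log n$. Finally, $n(h/L)^2\log n\le T$ in this range of $L$.
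\end{proof}

\subsection{The assignment to blocks}

\begin{lemma}\label{outside}
With $t_0=u^4T$, we have $H_{\rm out}(t+t_0)\le\frac12H(t)+\rho^4n$.
\end{lemma}

\begin{proof}
Let $\sigma$ have density $f_t$. Let $g$ be an independent copy of $g_{t_0}$ followed by a uniform rotation, so that $g\sigma$ has density $f_{t+t_0}$. Reveal $\sigma$ one marker at a time. When $m$ markers are left, let $R_m$ be the set of free sites, $U_m$ the uniform law on $R_m$, and $\nu_m$ the conditional law of the position of the next marker. Then
$$
H(t)=\sum_mE\,\KL(\nu_m\|U_m).
$$

Write $B(x)$ for the block containing $x$. The number of block assignments is at most $\prod_B(n/|B|)^{|B|}$. Also, conditioning on the exact positions of earlier markers, rather than on their blocks, can only decrease Shannon entropy. So for fixed $g$, the relative entropy of the block assignment of $g\sigma$ is at most
$$
\sum_mE\sum_x\nu_m(x)\log\sum_y\nu_m(y)\,\frac{n\,\one\{B(gy)=B(gx)\}}{|B(gx)|}.
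$$
By convexity, $H_{\rm out}(t+t_0)$ is at most the average of this over $g$. By Jensen's inequality, we may move that average inside the logarithm.

Let $1+\xi(y-x)$ be the average over $g$ of the fraction in the last display. To compute it, put
$$
\zeta(z)=\sum_B\frac{|\{x:\ x\in B,\ x+z\in B\}|}{|B|}.
$$
This function is even, has sum $n$, and is at most $\zeta(0)\le3n/h$. We have $1+\xi(0)=\zeta(0)$, and $1+\xi=P_{t_0}\zeta$ away from $0$, where $P_t$ is the common chain.

Away from $0$, write $\zeta=(n-\zeta(0))\nu$, and let $\nu'$ be uniform on $z\ne0$. Both probability vectors are at most $C/L$. By (\ref{theta}) and (\ref{hminus}), $\|P_T(\nu-\nu')\|^2\le C/n$. By Lemma \ref{sob}(a), the spectral gap on even functions is at least $c/T$. It follows that
$$
\varepsilon^2:=\frac1n\sum_z\xi(z)^2\le Ce^{-cu^4}+\frac{Cn}{h^2},\qquad\text{so that}\qquad\varepsilon\le\rho^4/2 .
$$

The function $F(x)=\sum_y\nu_m(y)\xi(y-x)$ also has mean square at most $\varepsilon^2$ on $\Z_n$. So its mean square on $R_m$ is at most $\varepsilon^2n/m$. The variational inequality $E_\nu\phi\le\KL(\nu\|U)+\log E_Ue^\phi$, applied to $\phi=2\log(1+F)$, gives
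$$
\sum_x\nu_m(x)\log(1+F(x))\le\frac12\KL(\nu_m\|U_m)+\varepsilon\sqrt{n/m}.
$$
Summing over $m$ gives $H_{\rm out}(t+t_0)\le H(t)/2+2\varepsilon n$.
\end{proof}

\subsection{Proof of Theorem \ref{dense}}

The integral of $\Ic$ over $[t+t_0,t+2t_0]$ is at most $H(t)$. So there is a time $s$ in this interval with $\Ic(s)\le H(t)/t_0$. Since $H$ is decreasing, Lemmas \ref{inside} and \ref{outside} give
$$
H(t+2t_0)\le H(s)\le\left(\frac12+\frac Cu\right)H(t)+2\rho^4n\le\frac34H(t)+2\rho^4n .
$$
Start from $H(0)\le n\log n$ and iterate $\lceil u^4\rceil$ times. This takes time at most $3u^8T$ and leaves $H\le9\rho^4n$. Adding $\log n$ proves the theorem. \qed

\section{Completion of the proof of Theorem \ref{main}}

\subsection{The upper bound}

We use the following standard facts, see Diaconis (1988). The irreducible representations of $S_n$ are indexed by partitions $\alpha$ of $n$. Their dimension $d_\alpha$ is the number of standard tableaux of shape $\alpha$, and tensoring with the sign representation replaces $\alpha$ by its conjugate $\alpha'$. Let $\pi$ be the uniform law. For a measure $\nu$ of total mass $|\nu|$, Cauchy--Schwarz and Plancherel's formula give
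\begin{equation}\label{planch}
\big\|\nu-|\nu|\pi\big\|_1^2\le\sum_{\alpha\ne(n)}d_\alpha\|\hat\nu(\alpha)\|_{\HS}^2 .
\end{equation}
Suppose $\alpha_1=n-k$, and let $\bar\alpha$ be $\alpha$ without its first row. Then $d_\alpha\le\binom nkd_{\bar\alpha}$. By Young's rule, $\alpha$ occurs $d_{\bar\alpha}$ times in $\ell^2(\Omega_k)$ and does not occur in $\ell^2(\Omega_{k-1})$. So it occurs $d_{\bar\alpha}$ times in $\Top_k$.

Let $\mu_t$ be the law of $g_t$, and let $t_1=3u^8T$. Let $\mu'$ be the restriction of $\mu_{t_1}$ to the set where its density $f$ is at most $e^{\rho^2n}$. By Theorem \ref{dense}, $E_{\mu_{t_1}}(\log f)_+\le\rho^3n+1$, so $|\mu'|\to1$. Plancherel's formula gives
\begin{equation}\label{trunc}
\sum_\alpha d_\alpha\|\hat\mu'(\alpha)\|_{\HS}^2\le e^{\rho^2n}.
\end{equation}
Let $\bar\mu=P(g_W\in\cdot\,,\ \Gc)$ and $M=\lceil(1+\delta/2)(\log n)/(2u)\rceil$, and put
$$
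\nu=\mu'*\mu'*\mu_T*\bar\mu^{*M}.
$$
Then $\nu\le\mu_t$ for $t=2t_1+T+MW$, which is at most $(1+\delta)(T/2)\log n$. Also $|\nu|\to1$, because $MD^{-1/4}\to0$. Since $d(t)$ is decreasing, it suffices to show that the sum in (\ref{planch}) tends to $0$. There are three ranges.

\mn{\bf Long first row.} Let $1\le k\le\rho n$. The matrix of $\bar\mu$ on $\ell^2(\Omega_k)$ is $K_k$. By Theorem \ref{sparse}, the terms with $\alpha_1=n-k$ contribute at most
$$
\binom nk\big\|K_k^M|_{\Top_k}\big\|_{\HS}^2\le\frac{n^k}{k!}\cdot k!\,n^{o(1)k}\cdot e^{-2(1-o(1))uk(M-q)}=n^{-(\delta/2-o(1))k}.
$$
The sum over $k$ tends to $0$.

\mn{\bf Long first column.} Let $\alpha_1'=n-k$ with $0\le k\le\rho n$. Realize $\alpha$ inside $\ell^2(\Omega_k)$ twisted by the sign, and let $\psi$ be a unit vector. Let $\tau$ be the transposition of the endpoints of a uniformly chosen allowed arc.

In the untwisted action, $\psi-\tau\psi$ only involves tuples containing one of the two endpoints, so $E\|\psi-\tau\psi\|^2\le8k/n$. In the twisted action, the parallelogram law then gives $E\|\psi-\tau\psi\|^2\ge4-8\rho$. As $\tau$ is the product of the reversals of the arc and of its interior, the left side is at most $8\langle\psi,\Delta\psi\rangle$, where $-\Delta$ is the generator of the chain in this representation.

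Thus $\Delta\ge1/4$ and $\|\hat\mu_T(\alpha)\|\le e^{-T/4}$. By (\ref{trunc}), these terms contribute at most $e^{\rho^2n-n/2}\to0$.

\mn{\bf The remaining shapes.} Now $\alpha_1$ and $\alpha_1'$ are both less than $n-\rho n$. Every box $(i,j)$ of $\alpha$ has $i+j-1<n-\rho n$. This is clear if $i=1$ or $j=1$, and otherwise it follows from $ij\le n$.

Filling the antidiagonals one after another, each in any order, produces a standard tableau. An antidiagonal with $m$ boxes can be filled in at least $2^{m-1}$ ways, and there are fewer than $n-\rho n$ antidiagonals. So $d_\alpha\ge2^{\rho n}$. By (\ref{trunc}), $\|\hat\mu'(\alpha)\|^2\le e^{\rho^2n}2^{-\rho n}$. Using (\ref{trunc}) again for the second factor $\mu'$, these terms contribute at most $e^{2\rho^2n}2^{-\rho n}\to0$.

\medskip This proves the upper bound.

\subsection{The lower bound}

Let $t=(1-\delta)(T/2)\log n$. By passing to subsequences, we may treat the cases $T=n$ and $T>n$ separately.

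\mn{\bf Adjacencies.} Suppose $T=n$, so that $L\ge cn^{2/3}$. The number of initial adjacencies that have not been cut by time $t$ has mean $ne^{-2t/n}=n^\delta$. Two given adjacencies are cut simultaneously at rate at most $2/(nL)$. So both survive with probability at most
$$
e^{-4t/n+2t/(nL)}=(1+o(1))e^{-4t/n}.
$$
By Chebyshev's inequality, the number of survivors tends to infinity in probability. Under $\pi$, the expected number of initial adjacencies present is $2n/(n-1)$. Hence $d(t)\to1$.

\mn{\bf Locations.} Suppose $T>n$, so that $L\le Cn^{2/3}$ and $\gamma:=\gamma_1\sim1/T$. Put
$$
\Phi=\sum_xe_1(g_t(x)-x),\qquad\Phi'=\sum_xe_1(g_t(x)+x).
$$
Then $E\Phi=ne^{-\gamma t}$, so $|E\Phi|^2=n^{1+\delta+o(1)}$. Under $\pi$, the second moment of $\Phi$ is $O(n)$. It is therefore enough to prove that $E|\Phi|^2\le(1+o(1))|E\Phi|^2$.

Let $F(z)=\cos(2\pi z/n)$ on $z\neq0$, and use the common chain. Expanding the squares gives
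\begin{equation}\label{second}
E|\Phi|^2\le E|\Phi|^2+E|\Phi'|^2=2n+2n\langle F,P_tF\rangle .
\end{equation}
Let $r=(\Ac+2\gamma)F$. If $|z|>L$, no allowed arc contains both markers, so $r(z)=0$. If $|z|\le L$, the chain jumps at rate $O(L/n)$ and each jump changes $F$ by $O(L^2/n^2)$, so $|r(z)|\le C\gamma$.

The centred function $F_0=F+1/(n-1)$ satisfies $(\Ac+2\gamma)F_0=\xi$, where $\xi=r+2\gamma/(n-1)$ has sum zero. Apply Lemma \ref{sob}(b) to $r/(\gamma L)$ with $s=L$, and Lemma \ref{sob}(a) to the constant term. For even $f$ we get
$$
\langle\xi,f\rangle^2=\langle\xi,f-f_*\rangle^2\le C\gamma^2(n\log n+T/n)\,\Ec(f)\le C\gamma\log n\ \Ec(f).
$$
So the spectral measure $m$ of $F_0$, which has total mass at most $n/2$, satisfies
$$
\int\frac{(\mu-2\gamma)^2}\mu\,m(d\mu)\le C\gamma\log n .
$$
It gives mass at most $C\log^5n$ to the interval $[0,2\gamma(1-\log^{-2}n)]$. Since $\gamma t=O(\log n)$, we conclude that
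$$
\langle F,P_tF\rangle\le(1+o(1))\frac n2e^{-2\gamma t}+C\log^5n .
$$
Inserting this in (\ref{second}) gives $E|\Phi|^2\le(1+o(1))|E\Phi|^2$. Hence $d(t)\to1$, and Theorem \ref{main} is proved. \qed

\section*{REFERENCES}

\mn Berestycki, N. and Durrett, R. (2006) A phase transition in the random transposition random walk. {\it Probab. Theory Related Fields} 136, 203--233

\mn Cancrini, N., Caputo, P. and Martinelli, F. (2006) Relaxation time of $L$-reversal chains and other chromosome shuffles. {\it Ann. Appl. Probab.} 16, 1506--1527

\mn Defant, C. (2026) Cutoff for the adjacent transposition shuffle on a cycle. arXiv:2609.40076

\mn Diaconis, P. (1988) {\it Group Representations in Probability and Statistics.} Institute of Mathematical Statistics, Hayward

\mn Diaconis, P. and Shahshahani, M. (1981) Generating a random permutation with random transpositions. {\it Z. Wahrsch. Verw. Gebiete} 57, 159--179

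\mn Durrett, R. (2003) Shuffling chromosomes. {\it J. Theoret. Probab.} 16, 725--750

\mn Gowers, W. T. (2008) Quasirandom groups. {\it Combin. Probab. Comput.} 17, 363--387

\mn Impagliazzo, R., Levin, L. A. and Luby, M. (1989) Pseudo-random generation from one-way functions. {\it Proceedings of the 21st ACM Symposium on Theory of Computing}, 12--24

\mn Kipnis, C. and Varadhan, S. R. S. (1986) Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. {\it Comm. Math. Phys.} 104, 1--19

\mn Lacoin, H. (2016) Mixing time and cutoff for the adjacent transposition shuffle and the simple exclusion. {\it Ann. Probab.} 44, 1426--1487

\mn Lubetzky, E. and Sly, A. (2016) Information percolation and cutoff for the stochastic Ising model. {\it J. Amer. Math. Soc.} 29, 729--774

\mn Morris, B. (2009) Improved mixing time bounds for the Thorp shuffle and $L$-reversal chain. {\it Ann. Probab.} 37, 453--477

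\mn Wilson, D. B. (2004) Mixing times of lozenge tiling and card shuffling Markov chains. {\it Ann. Appl. Probab.} 14, 274--325

\end{document}
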